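\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bigO}{\mathcal{O}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\re}{Re}

\title[Horocyclic convergence for H\'enon maps]{Horocyclic convergence and continuity of Julia sets for partially hyperbolic H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

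\begin{document}

\begin{abstract}
Let $f$ be a dissipative complex H\'enon map of any degree $d$, with a dominated splitting on its Julia set. We determine the sequences $f_n\to f$ along which the Julia sets $J$ and $J^+$ converge. If the semi-parabolic cycles of $f$ are non-degenerate, these are exactly the sequences whose multipliers converge horocyclically, and $f_n$ is then hyperbolic for large $n$ unless a semi-parabolic cycle persists. Radu and Tanase proved continuity for real radial perturbations of quadratic maps with small Jacobian. The main step is to show that $J=J^*$ and that the interior of $K^+$ consists of finitely many attracting and semi-parabolic basins. Lyubich and Peters proved this for $|\Jac f|<1/d^2$. We prove it for $|\Jac f|<1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The Julia set of a polynomial varies discontinuously at a parabolic parameter, as Douady and Lavaurs discovered \cite{D}. McMullen \cite{Mc} showed that continuity can be restored by asking the multipliers to converge horocyclically. For the family $\lambda z+z^2$ this condition is also necessary; see Wang \cite{W} and the earlier work discussed there. In this paper we prove the corresponding necessary and sufficient criterion in $\C^2$.

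By a \emph{H\'enon map} $f$ we mean a finite composition of maps $(x,y)\mapsto(p(x)-by,x)$, with $\deg p\geq2$ and $b\neq0$. We denote its degree by $d$, and we always assume that $f$ is dissipative, that is, $|\Jac f|<1$. Let $K^\pm$ be the sets of points with bounded forward or backward orbit. Put $K=K^+\cap K^-$, $J^\pm=\partial K^\pm$ and $J=J^+\cap J^-$, and let $J^*\subset J$ be the closure of the saddle periodic points. We write $f_n\to f$ when the factors keep their degrees and their coefficients converge. The objects attached to $f_n$ carry the index $n$. Sets converge in the Hausdorff topology of the one-point compactification of $\C^2$.

A point $o$ of period $k$ is \emph{semi-parabolic} if one eigenvalue $\lambda$ of $Df^k_o$ is a root of unity, say of order $q$. The \emph{basin} $\B$ of its cycle is the set of points near which the iterates converge locally uniformly to the cycle. The cycle is \emph{non-degenerate} if $o$ has the least possible multiplicity, $q+1$, as a fixed point of $f^{kq}$.

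Bedford, Smillie and Ueda \cite{BSU} proved that $J$ and $J^+$ are discontinuous at a non-degenerate semi-parabolic point with $\lambda=1$. Radu and Tanase \cite{RT2} obtained a positive result for the quadratic maps $H_{\lambda,\nu}$ which have a fixed point with eigenvalues $\lambda$ and $\nu$. For each root of unity $\lambda$ they found $\delta>0$ such that the sets $J$ and $J^+$ of $H_{(1+t)\lambda,\nu_t}$ converge to those of $H_{\lambda,\nu}$, provided that $t\to0$ through real values, $|\nu_t|<\delta$ and $\nu_t\to\nu$. Their proof is a perturbation from dimension one.

We replace smallness of the Jacobian by an intrinsic condition, which plays the role of having no critical point in the Julia set. The map $f$ has a \emph{dominated splitting} on $J$ if there is a continuous invariant splitting $T_J\C^2=E^s\oplus E^c$ into complex lines such that $\|Df^k|_{E^s}\|\leq\frac12\|Df^k|_{E^c}\|$ at every point of $J$, for some $k\geq1$.

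Let $f_n\to f$, and let $o$ be a semi-parabolic point of $f$ as above. Choose fixed points $o_n\to o$ of $f_n^k$, with eigenvalues $\lambda_n\to\lambda$. The convergence is \emph{horocyclic} at the cycle if
\begin{equation}\label{eq:horo}
\left|\re\frac{1}{1-\lambda_n^q}\right|\longrightarrow\infty,
\end{equation}
where the left side is read as $\infty$ when $\lambda_n^q=1$. The sequence is \emph{trapping} at the cycle if, for every compact set $S\subset\B$ and every neighborhood $V$ of the cycle, there is $m$ such that $f_n^j(S)\subset V$ for all $j,n\geq m$.

\begin{thm}[\textbf{Continuity}]\label{thm:cont}
Let $f$ be a dissipative H\'enon map with a dominated splitting on $J$, and let $f_n\to f$. The following are equivalent:
\begin{itemize}
\item[(a)] $J_n^+\to J^+$;
\item[(b)] $J_n\to J$;
\item[(c)] the sequence is trapping at every semi-parabolic cycle of $f$.
\end{itemize}
If the semi-parabolic cycles of $f$ are non-degenerate, these are also equivalent to:
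\begin{itemize}
\item[(d)] the convergence is horocyclic at every semi-parabolic cycle of $f$.
\end{itemize}
\end{thm}

For small $\nu\neq0$, the map $H_{\lambda,\nu}$ has a dominated splitting on $J$ and a single semi-parabolic cycle, which is non-degenerate (see \cite{RT1} and \cite[\S1]{LP2}). So for arbitrary complex $(\lambda_n,\nu_n)\to(\lambda,\nu)$, the Julia sets converge if and only if \eqref{eq:horo} holds. The continuity theorem of \cite{RT2} is the case where $\lambda_n/\lambda$ is real. Already in dimension one, horocyclic convergence of multipliers does not imply continuity at a degenerate point, by an example of Oudkerk recalled in \cite{W}. This is why we state condition (c).

\begin{thm}[\textbf{Hyperbolicity}]\label{thm:hyp}
Let $f$ be as in Theorem \ref{thm:cont}, with non-degenerate semi-parabolic cycles, and let $f_n\to f$ horocyclically at each of them. For large $n$, the map $f_n$ has a dominated splitting on $J_n$. It is hyperbolic unless $\lambda_n^q=1$ at one of these cycles.
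\end{thm}

Thus, near $f$, hyperbolicity holds as soon as each $\lambda_n^q$ lies in one of two small disks tangent to the unit circle at $1$. In \cite{RT2} it was obtained for real $\lambda_n^q$, in the quadratic family with small Jacobian. Both theorems rest on the following result.

\begin{thm}[\textbf{Structure}]\label{thm:struct}
Let $f$ be a dissipative H\'enon map with a dominated splitting on $J$. Then $\Int K^+$ is the union of the basins of finitely many attracting and semi-parabolic cycles, all other cycles are saddles, and $J=J^*$. If there is no semi-parabolic cycle, then $f$ is hyperbolic.
\end{thm}

Lyubich and Peters \cite{LP2} proved this when $|\Jac f|<1/d^2$. They adapt Ma\~n\'e's argument \cite{Ma}, and the bound on the Jacobian lets them control the degrees of strong stable manifolds through Wiman's theorem. Under the same bound, Guerini and Peters \cite{GP} deduced $J=J^*$ from a dominated splitting on $J^*$, a hypothesis that we do not treat. From \cite{LP2} we take the idea that the part of $\Int K^+$ far from $J^+$ plays the role of the critical points, and that one should pull back disks which avoid its orbit. We do not estimate degrees. We prove a lower bound of Koebe type for horizontal derivatives (Proposition \ref{prop:key}), and we apply it at the times when that orbit comes closest to $J^+$. The proof occupies Section \ref{ch:struct}.

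The behavior inside one basin can be decided with no global hypothesis.

\begin{thm}[\textbf{Implosion}]\label{thm:impl}
Let $\B$ be the basin of a semi-parabolic cycle of an arbitrary dissipative H\'enon map $f$, and let $f_n\to f$. The sets $J_n^+$ have no limit point in $\B$ if and only if the sequence is trapping at the cycle. For a non-degenerate cycle, this holds if and only if the convergence is horocyclic there.
\end{thm}

In particular, the choice of $o_n$ in \eqref{eq:horo} is irrelevant for a non-degenerate cycle. The transit maps of \cite{BSU} and of Dujardin and Lyubich \cite{DL} produce implosion along suitable sequences. Theorem \ref{thm:impl} shows that, at a non-degenerate cycle, it occurs along every sequence which is not horocyclic.

Theorems \ref{thm:cont}, \ref{thm:hyp} and \ref{thm:impl} are proved in Section \ref{ch:cont}. We end with two examples. The first shows that the theorem of \cite{RT2} is false on the whole range $|\nu|<1$: for $\lambda=-1$ it fails at $\nu=\sqrt3-2$. The second is a semi-parabolic map with a dominated splitting and $|\Jac f|>1/d^2$. We do not discuss connectivity or structural stability, which are also studied in \cite{RT2}, or limits with zero Jacobian. We also leave open the global continuity problem for maps with rotation domains or wandering components.

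\section{H\'enon maps with a dominated splitting}\label{ch:struct}

\subsection{Preliminaries}\label{sec:prelim}

A \emph{Fatou component} is a component of $\Int K^+$. We use the following standard facts about dissipative H\'enon maps.
\begin{itemize}
\item[(F1)] The Green functions $G^\pm\geq0$ vanish exactly on $K^\pm$, are pluriharmonic off $J^\pm$, and satisfy $G^\pm\circ f=d^{\pm1}G^\pm$. They are jointly continuous in the map and the point. The sets $\{G^+\leq s,\ G^-\leq s\}$ are compact, and locally uniformly bounded in $f$. We have $K^-=J^-$, and each iterate of $f$ has finitely many fixed points \cite{FM,BS1,BS3}.
\item[(F2)] For any saddle $p$, the manifold $W^s(p)$ is dense in $J^+$ and $W^u(p)$ is dense in $J^-$ \cite{BS2}. Transverse homoclinic points lie in $J^*$.
\item[(F3)] Suppose that an orbit in a periodic Fatou component $U$ has a limit point in $U$. Then $U$ lies in an attracting basin or is a \emph{rotation basin}. In the latter case $U$ is attracted to a properly embedded disk or annulus $\Sigma\subset U$, on which the return map is conjugate to an irrational rotation. In both cases compact subsets of $U$ have relatively compact forward orbits in $\Int K^+$ \cite{BS2}.
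\item[(F4)] A semi-parabolic basin $\B$ has finitely many components, each biholomorphic to $\C^2$. An orbit converging to the cycle lies either in a strong stable manifold of the cycle, and converges exponentially fast, or in $\B$, and does not \cite{U,Ha}.
\end{itemize}

For the rest of this section $f$ has a dominated splitting on $J$. We fix a saddle $p$ and write $r(w)=\dist(w,J^+)$.

\subsection{Horizontal and vertical cones}\label{sec:cones}

Extend $E^s$ and $E^c$ continuously to a compact neighborhood $N_0$ of $J$. Write tangent vectors as $v=v^c+v^s$, and choose $C_0\geq1$ with $|v^c|,|v^s|\leq C_0|v|$. Set
\[
\mathcal C^h_\alpha(w)=\{|v^s|\leq\alpha|v^c|\},\qquad \mathcal C^v_\alpha(w)=\{|v^c|\leq\alpha|v^s|\}.
\]
Vectors in $\mathcal C^h_{1/4}$ are called \emph{horizontal}, and vectors in $\mathcal C^v_{1/4}$ \emph{vertical}. Note that
\begin{equation}\label{eq:comp}
\tfrac23|v|\leq|v^c|\leq2|v|\quad\text{for } v\in\mathcal C^h_{1/2},
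\end{equation}
and symmetrically in $\mathcal C^v_{1/2}$. Domination and dissipation imply that $E^s$ is uniformly contracted. After replacing $f$ by an iterate and shrinking $N_0$, we may therefore assume that whenever $w,f(w)\in N_0$,
\begin{equation}\label{eq:cones}
\begin{gathered}
Df_w\text{ maps non-vertical vectors to horizontal vectors,}\\
|(Df_w)^{-1}v|\geq4|v|\quad\text{for }v\in\mathcal C^v_{1/2}(f(w)).
\end{gathered}
\end{equation}
The inverse then maps non-horizontal vectors to vertical ones. Hence:
\begin{equation}\label{eq:past}
\begin{gathered}
\text{if the backward orbit of $w$ stays in $N_0$, then every vector}\\
\text{at $w$ with bounded backward iterates is horizontal.}
\end{gathered}
\end{equation}

Since $J=J^+\cap K^-$, there is $s_0>0$ with $\Lambda:=J^+\cap\{G^-\leq ds_0\}\subset\Int N_0$. Put
\[
Y=\{G^-\leq s_0\},\qquad X=Y\cap\{G^+\leq1\}.
\]
Choose $\eta>0$ so small that, with $N=\{w:\dist(w,\Lambda)\leq\eta\}$,
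\begin{itemize}
\item[(i)] $B(w,3\eta)\subset N_0$ for $w\in N$;
\item[(ii)] if $w,w'\in N_0$ and $|w-w'|\leq3\eta$, then horizontal and vertical vectors at $w'$ lie in $\mathcal C^h_{1/2}(w)$ and $\mathcal C^v_{1/2}(w)$ respectively;
\item[(iii)] $G^-<ds_0$ on $B(w,\eta)$ for $w\in X$.
\end{itemize}
We make all these choices with room to spare. By (iii), if $w\in X$ then $f(B(w,\eta))\subset Y$, and if moreover $r(w)<\eta$ then $w\in N$.

At $w\in N$ we use the affine coordinates $(\xi,\upsilon)\mapsto w+\xi e^c+\upsilon e^s$, where $e^c$ and $e^s$ are unit vectors in $E^c(w)$ and $E^s(w)$. A \emph{horizontal graph of radius $R$ at $w$} is a holomorphic graph $\upsilon=\chi(\xi)$, $|\xi|<R$, with $\chi(0)=0$ and $|\chi'|\leq1/2$. \emph{Vertical graphs} are defined symmetrically.

\begin{lemma}[\textbf{Vertical disks}]\label{lem:vert}
Suppose that the forward orbit of $z\in W^s(p)$ stays in $N$. Then $W^s(p)$ contains a vertical graph $D(z)$ of radius $\eta$ at $z$, with vertical tangents, and $\diam f^j(D(z))\leq3\eta\,4^{-j}$ for $j\geq0$. At every point of $\Lambda$ there is a vertical graph of radius $\eta$ which lies in $J^+$ and satisfies the same diameter bound.
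\end{lemma}

\begin{proof}
This is the usual graph transform. For large $j$, the local stable manifold of the cycle of $p$ contains a vertical graph at $f^j(z)$, with vertical tangents and with radius independent of $j$. By \eqref{eq:comp} and \eqref{eq:cones}, the preimage of such a graph of radius $R\leq\eta$ contains one of radius $\min(\eta,4R/3)$ at the preceding point of the orbit. Pulling back $j$ times gives $D(z)$, and \eqref{eq:cones} gives the contraction. The last assertion follows from (F2) by taking limits.
\end{proof}

Put $C_1=4C_0$.

\begin{lemma}[\textbf{Crossing}]\label{lem:cross}
Let $w\in X$ and $C_1r(w)<R\leq\eta/3$. Every horizontal graph of radius $R$ at $w$ meets $W^s(p)$ transversally, and is not contained in $K^+$.
\end{lemma}

\begin{proof}
Take $z\in W^s(p)$ with $|z-w|<R/C_1$. Then $z\in\Lambda$, and its coordinates at $w$ satisfy $|\xi_0|,|\upsilon_0|<R/4$. By (ii) and \eqref{eq:comp}, the disk $D(z)$ contains a graph $\xi=\varphi(\upsilon)$ over $|\upsilon-\upsilon_0|<\eta/3$, with $|\varphi'|\leq1/2$. If the given graph is $\upsilon=\chi(\xi)$, then $\varphi\circ\chi$ maps $\D_R$ into $\D_{5R/8}$, so it has a fixed point. The resulting intersection is transverse. At that point the derivatives of the iterates along the horizontal graph are unbounded. By Cauchy's estimate the graph does not lie in $K^+$.
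\end{proof}

\begin{lemma}\label{lem:disks}
Every holomorphic map from a disk to $J$ is constant. If $D\subset K^+$ is a vertical graph at $z\in J$, then $G^-|_D$ is not harmonic near $z$.
\end{lemma}

\begin{proof}
Vectors tangent to a disk in $K$ have bounded backward iterates. By \eqref{eq:past} they are horizontal at points of $J$. So a non-constant disk in $J$ would contain a horizontal graph, contrary to Lemma \ref{lem:cross}. If $G^-|_D$ were harmonic near its zero $z$, it would vanish near $z$. This would give a disk in $K$ whose tangent at $z$ is not horizontal.
\end{proof}

\subsection{An expansion estimate}\label{sec:key}

Let $L\geq1$ bound $\|(Df_w)^{-1}\|$ on $N_0$. Fix the constants
\[
C=64C_1,\qquad M=4C_1,\qquad 0<\delta<\frac{\eta}{12MCL}.
\]
Let $w\in X$ with $r(w)\leq\delta$, let $v$ be a horizontal unit vector at $w$, and let $t\geq0$. Denote by $\sigma_t(w,v)$ the supremum of the $s\leq\eta$ such that $G^+\leq t$ on $\{w+\zeta v:|\zeta|\leq s\}$, or $0$ if there is none. Lemma \ref{lem:cross} gives $\sigma_0(w,v)\leq2C_1r(w)$. The functions $\sigma_t$ are upper semicontinuous on a compact set, and decrease to $\sigma_0$ as $t\downarrow0$. By Dini's theorem there is a positive increasing function $\omega$, with $\omega(t)\to0$ as $t\to0$, such that
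\begin{equation}\label{eq:dini}
\sigma_t(w,v)\leq2C_1\big(r(w)+\omega(t)\big).
\end{equation}

The role of the critical set is played by
\[
Z=\{w\in Y\cap K^+:\ r(w)\geq\delta\},
\]
which is a compact subset of $\Int K^+$. Choose $\epsilon\in(0,1)$ such that $\omega(\epsilon)\leq\delta$ and $r<\delta$ on $Y\cap\{0<G^+\leq\epsilon\}$. Put
\[
O_n=\{G^+\geq\epsilon\}\cup\bigcup_{j=0}^nf^j(Z),\qquad \epsilon_n=\omega(\epsilon d^{-n}).
\]
The closed sets $O_n$ increase, and $\delta\geq\epsilon_n\to0$. By construction,
\begin{equation}\label{eq:orbit}
w\in Y,\ f^n(w)\notin O_n\quad\Longrightarrow\quad f^j(w)\in X\cap N\ \text{ and }\ r(f^j(w))<\delta\quad(0\leq j\leq n).
\end{equation}

\begin{prop}[\textbf{Expansion estimate}]\label{prop:key}
Let $n\geq0$, let $w\in Y$ with $f^n(w)\notin O_n$, and let $v$ be a horizontal vector at $w$. Then
\begin{equation}\tag{$E_n$}
\dist(f^n(w),O_n)\,|v|\ \leq\ C\,\big(r(w)+\epsilon_n\big)\,|Df^n_wv|.
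\end{equation}
\end{prop}

The proof is by induction on $n$. The inequality $(E_{n-1})$ guarantees that an inverse branch exists, and Koebe's theorem then gives $(E_n)$ with the same constant. We isolate the first step, since it is used twice.

\begin{lemma}[\textbf{Lifting}]\label{lem:lift}
Let $n\geq1$ and assume $(E_{n-1})$. Let $w\in Y$ with $a=f^n(w)\notin O_n$, and let $v$ be a horizontal unit vector at $w$. For $\zeta\in\D_\eta$ put $\Gamma(\zeta)=f^n(w+\zeta v)$, and let $F(\zeta)$ be the $\xi$-coordinate of $\Gamma(\zeta)$ at $a$. Let $\Omega\subset B(a,\eta)$ be an open neighborhood of $a$ with $\dist(\Omega,O_n)\geq\rho>0$, and let $0<R\leq M\rho$. Then one of the following holds:
\begin{itemize}
\item[(a)] $F$ has an inverse branch $\varphi:\D_R\to\D_\eta$ with $\varphi(0)=0$, and $\Gamma(\varphi(\D_R))$ is a horizontal graph of radius $R$ at $a$, contained in $\Omega$;
\item[(b)] there is a path $\gamma$ in $\D_\eta$, starting at $0$, such that $\Gamma\circ\gamma$ has length at most $3R/2$, lies in $\overline\Omega$ and ends on $\partial\Omega$. The path $f(w+\gamma v)$ lies in $Y$ and has horizontal tangents.
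\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\Gamma(\zeta)\in\overline\Omega$. The point $w'=f(w+\zeta v)$ lies in $Y$ by (iii), and $f^{n-1}(w')\notin O_{n-1}$. By \eqref{eq:orbit}, (ii) and \eqref{eq:cones}, the vectors $v'=Df_{w+\zeta v}v$ and $\Gamma'(\zeta)$ are horizontal. We have $|v'|\geq1/L$ and $r(w')+\epsilon_{n-1}\leq2\delta$. So $(E_{n-1})$ at $w'$, together with (ii) and \eqref{eq:comp}, gives
\[
|F'(\zeta)|\geq\tfrac23|\Gamma'(\zeta)|\geq\frac{\rho}{3CL\delta}.
\]
Lift the radii of $\D_R$ by $F$, starting at $0$. As long as the $\Gamma$-image of a lift stays in $\overline\Omega$, this image has length at most $3R/2$, and the lift has length at most $3MCL\delta<\eta/2$. So the lift can be continued until its image reaches $\partial\Omega$. If this happens for some radius, we have (b). Otherwise the lifts define the branch $\varphi$ in (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
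We may assume $|v|=1$. For $n=0$, inequality \eqref{eq:dini} gives $\sigma_\epsilon(w,v)\leq4C_1\delta<\eta$. Therefore
\[
\dist(w,O_0)\leq\sigma_\epsilon(w,v)\leq2C_1(r(w)+\epsilon_0),
\]
which implies $(E_0)$.

Let $n\geq1$, $a=f^n(w)$ and $\rho_n=\dist(a,O_n)$. The bound just obtained, applied at $a$, gives $\rho_n<\eta$. Apply Lemma \ref{lem:lift} with $\Omega=B(a,\rho_n/2)$, $\rho=\rho_n/2$ and $R=\rho_n/4$. Case (b) is impossible because $3R/2<\rho_n/2$. So there is a univalent branch $\varphi$ on $\D_R$. By Koebe's theorem its image contains the disk of radius $\rho_n/(16|F'(0)|)$ about $0$. For $\zeta$ in this image we have $G^+(\Gamma(\zeta))<\epsilon$, that is, $G^+(w+\zeta v)<\epsilon d^{-n}$. By \eqref{eq:dini},
\[
\rho_n\leq32C_1(r(w)+\epsilon_n)|F'(0)|\leq64C_1(r(w)+\epsilon_n)|Df^n_wv|. \qedhere
\]
\end{proof}

\begin{cor}\label{cor:length}
Let $\gamma$ be a path in $Y$ with horizontal tangents, starting at $w$. Suppose that $f^n\circ\gamma$ has length $\ell$ and stays at distance at least $\rho>0$ from $O_n$. Then $\gamma$ has length at most $e^{C\ell/\rho}(r(w)+\epsilon_n)$.
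\end{cor}

\begin{proof}
Let $s(t)$ and $\ell(t)$ be the lengths of $\gamma$ and $f^n\circ\gamma$ up to time $t$. Since $r(\gamma(t))\leq r(w)+s(t)$, inequality $(E_n)$ gives $s'\leq C\rho^{-1}(r(w)+\epsilon_n+s)\,\ell'$. Integrate.
\end{proof}

\subsection{Periodic Fatou components}\label{sec:periodic}

The next lemma contains a version of Fatou's snail lemma; compare \cite{LP1}. We give the proof in our setting.

\begin{lemma}\label{lem:periodic}
A periodic Fatou component $U$ is a rotation basin, or lies in an attracting or semi-parabolic basin.
\end{lemma}

\begin{proof}
Let $g$ be an iterate of $f$ fixing $U$. By (F3) we may assume that every limit of the maps $g^n|_U$ takes its values in $\partial U\cap K\subset J$. By Lemma \ref{lem:disks} these limits are constant. They commute with $g$, so they are fixed points. Hence $|g^{n+1}-g^n|\to0$. As $g$ has finitely many fixed points, $g^n$ converges locally uniformly on $U$ to one of them, $o\in J$. This point is neither a sink nor a saddle, so its eigenvalues satisfy $|\nu|<1=|\lambda|$. We must show that $\lambda$ is a root of unity. Suppose it is not.

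Choose coordinates $(x,y)$ on a small bidisk centered at $o$, in which $Dg_o$ is diagonal and the local strong stable manifold is $\{x=0\}$. Then
\[
g(x,y)=\big(\lambda x(1+\bigO(|x|+|y|)),\ \nu y+\bigO(|x|^2+|y|^2)\big).
\]
The vertical graph at $o$ given by Lemma \ref{lem:vert} is contracted exponentially, so it agrees with $\{x=0\}$ near $o$. Thus $\{x=0\}\subset J^+$. Write $g^n=(x_n,y_n)$. On compact subsets of $U$ we have $x_n\neq0$ for large $n$, and $x_{n+1}/x_n\to\lambda$. Also $|y_{n+1}/x_{n+1}|\leq(|\nu|+o(1))|y_n/x_n|+o(1)$, so $y_n/x_n\to0$.

Fix $z_0\in U$. We claim that the functions $x_n/x_n(z_0)$ form a normal family. Since $Dg$ is close to $Dg_o$, the map $g$ preserves the relation $|\Delta y|\leq|\Delta x|$ between pairs of points of the bidisk. Consider a ball in $U$ whose forward orbit stays in the bidisk. On each disk in this ball parallel to $(1,0)$ or $(1,1)$, the function $x_n$ is univalent and omits $0$. By Koebe's theorem, $dx_n/x_n$ is locally bounded in the ball, uniformly in $n$. Every point of $U$ has a forward image in such a ball, and the claim follows.

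By Lemma \ref{lem:cross}, $W^s(p)$ contains points $(\beta_j,0)$ with $0\neq\beta_j\to0$. By Lemma \ref{lem:vert}, it contains graphs $x=\varphi_j(y)$ over a fixed disk, with $\varphi_j(0)=\beta_j$ and $\varphi_j'$ uniformly bounded. Since $|x_{n+1}/x_n|\to1$, we can choose $n_j$ with $|x_{n_j}(z_0)/\beta_j|\to1$. Along a subsequence, $x_{n_j}/\beta_j$ converges on $U$ to a function $\psi$ with $|\psi(z_0)|=1$ and $\psi\circ g=\lambda\psi$. So $\psi$ is non-constant, and its image is open and invariant under an irrational rotation. In particular $\psi$ takes the value $1$. As $y_n/x_n\to0$, we have
\[
\big(x_{n_j}-\varphi_j(y_{n_j})\big)/\beta_j\longrightarrow\psi-1.
\]
By Hurwitz's theorem, $U=g^{n_j}(U)$ meets $W^s(p)\subset J^+$, a contradiction.
\end{proof}

\subsection{Wandering components}\label{sec:wandering}

The set $Z$ meets finitely many Fatou components. Split it into the compact parts $Z_{\rm per}$ and $Z_{\rm wan}$ lying in periodic and in wandering components. Put
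\[
Q=\{G^+\geq\epsilon\}\cup\overline{\textstyle\bigcup_{j\geq0}f^j(Z_{\rm per})}.
\]
By Lemma \ref{lem:periodic} and (F3), the set $Q$ misses the wandering components, and $Q\cap J^+$ is a finite set of semi-parabolic points.

\begin{prop}\label{prop:nowander}
The map $f$ has no wandering Fatou component.
\end{prop}

\begin{proof}
Suppose the contrary. Choose $z_*\in Y$ in a wandering component, outside the strong stable manifolds of the points of $Q\cap J^+$. Let $A=Z_{\rm wan}\cup\{z_*\}$. There is $m$ such that
\begin{equation}\label{eq:m}
f^j(U)\cap Z=\emptyset\quad\text{for all $j\geq m$ and all components $U$ meeting $A$.}
\end{equation}
On the wandering components, consider the positive continuous function
\[
\tau(w)=\frac{r(w)}{\dist(w,Q)}.
\]
The limit points of the orbit of $z_*$ lie in $J^+$. By (F4), they do not all lie in $Q$. Therefore the minimum $t_n$ of $\tau$ on $A\cup f(A)\cup\dots\cup f^n(A)$ tends to $0$. For infinitely many $n$ this minimum is attained at a point $a=f^n(z)$ with $z\in A$. Take such an $n$, large. Let $U$ be the component containing $a$, and put
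\[
k=n-m,\qquad w=f^m(z),\qquad r=r(a),\qquad \Omega=U\cap B(a,4C_1r).
\]

We claim that $\dist(\Omega,O_k)\geq r/2$. Suppose that $b\in O_k$ is at distance less than $r/2$ from a point of $\Omega$. Then $|b-a|<(4C_1+1)r$, while $\dist(a,Q)=r/t_n$. For large $n$ this gives $\dist(b,Q)\geq r/(2t_n)$. So $b\in f^j(Z_{\rm wan})$ for some $j\leq k$. Since $n-j\geq m$, condition \eqref{eq:m} shows that $b\notin U$. The segment from $b$ to the nearby point of $\Omega$ thus meets $\partial U\subset J^+$, and $r(b)<r/2$. Hence $\tau(b)<t_n$, contrary to the definition of $t_n$.

In particular $a\notin O_k$, and $r<\delta$ by \eqref{eq:orbit}. Apply Lemma \ref{lem:lift} to $f^k$ at $w$, with this set $\Omega$, with $\rho=r/2$ and with $R=2C_1r$. Case (a) would give a horizontal graph of radius $2C_1r(a)$ at $a$ inside $K^+$, which Lemma \ref{lem:cross} forbids. So case (b) holds. The path $\Gamma\circ\gamma$ has length at most $3C_1r$, so it ends on $\partial U\subset J^+$. The path $f(w+\gamma v)$ therefore joins $f(w)$ to a point of $J^+$. Apply Corollary \ref{cor:length} to it, starting from that point, with the iterate $f^{k-1}$. We obtain
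\[
r(f(w))\leq e^{6CC_1}\epsilon_{k-1}.
\]
The right side tends to $0$ as $n\to\infty$. But $f(w)$ lies in $f^{m+1}(A)$, which is a fixed compact subset of $\Int K^+$. This is a contradiction.
\end{proof}

\subsection{The structure theorem}\label{sec:struct}

We now know that $Z=Z_{\rm per}$, so $O_n\subset Q$ for all $n$. By \eqref{eq:orbit}, the backward orbit of every point of $K^-\setminus Q$ stays in $N$.

\begin{proof}[Proof of Theorem \ref{thm:struct}]
\emph{Rotation basins.} Let $\Sigma\subset K$ be as in (F3). Then $\overline\Sigma\setminus\Sigma\subset J$. This set is infinite: otherwise a polynomial vanishing on it, but not identically on $\Sigma$, would violate the maximum principle. So it contains a point $z\notin Q$. Let $w\in\Sigma$ be close to $z$, and let $v\neq0$ be tangent to $\Sigma$ at $w$. By \eqref{eq:past}, $v$ is horizontal. There are $n_j\to\infty$ with $f^{n_j}(w)\to w$ and $Df^{n_j}_wv\to v$. Inequality $(E_{n_j})$ gives $\dist(w,Q)\leq Cr(w)$, which fails as $w\to z$. So there is no rotation basin, and $\Int K^+$ is a union of attracting and semi-parabolic basins.

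\emph{Cycles.} Let $w\notin Q$ be periodic, and let $v$ be a horizontal unit vector at $w$. For $n$ a multiple of the period,
\[
|Df^n_wv|\geq\frac{\dist(w,Q)}{C(r(w)+\epsilon_n)}.
\]
So $w$ is not a sink. Then $w\in J^+$, the right side tends to $\infty$, and $w$ is a saddle. Now $Q\cap K^+$ consists of the forward orbit of $Z$ and the finitely many cycles which attract it. Therefore
\begin{equation}\label{eq:fatou}
\begin{gathered}
\text{every non-saddle cycle is attracting or semi-parabolic,}\\
\text{and its basin meets $Z$.}
\end{gathered}
\end{equation}
In particular there are finitely many such cycles.

\emph{Hyperbolicity.} If there is no semi-parabolic cycle, then $Q\cap J=\emptyset$. Inequality $(E_n)$ gives $\|Df^n|_{E^c}\|\geq\dist(J,Q)/(C\epsilon_n)$ on $J$. So $E^c$ is uniformly expanded.

\emph{The equality $J=J^*$.} Let $z\in J\setminus Q$, and choose $\rho<\eta/3$ with $B(z,4\rho)\cap Q=\emptyset$. By \eqref{eq:past}, the tangents to $W^u(p)$ are horizontal at all points of $W^u(p)\setminus Q$ and along their backward orbits. Take $a\in W^u(p)\cap B(z,\rho)$. Lift the radii of $\D_\rho$ to $W^u(p)$ by the $\xi$-coordinate at $a$. The lifts have length at most $3\rho/2$, so they stay at distance at least $\rho$ from $Q$. By Corollary \ref{cor:length}, their images under $f^{-n}$ have length at most $e^{2C}(r(f^{-n}(a))+\epsilon_n)$, which tends to $0$. For some fixed $n$, these images therefore lie in a compact piece of the local unstable manifold. So all radii lift, and $W^u(p)$ contains a horizontal graph of radius $\rho$ at $a$. By (F2) we can take $a$ arbitrarily close to $z$. Lemma \ref{lem:cross} then gives transverse homoclinic points arbitrarily close to $z$. Hence $z\in J^*$.

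Finally, let $z$ belong to the finite set $J\cap Q$, and let $D\subset J^+$ be a vertical graph at $z$. If $z$ were an isolated zero of $G^-|_D$, this continuous function would be harmonic near $z$, contrary to Lemma \ref{lem:disks}. So $z$ is not isolated in $J$, and $z\in J^*$.
\end{proof}

\section{Continuity of Julia sets}\label{ch:cont}

Throughout this section $f_n\to f$. We denote by $\limsup A_n$ the set of limit points of sequences $z_n\in A_n$, and by $\liminf A_n$ the set of limits of such sequences. Saddles, compact pieces of their stable manifolds, and compact subsets of attracting basins persist under perturbation. With (F1) and (F2), this gives
\begin{equation}\label{eq:semi}
J^*\subset\liminf J_n,\qquad J^+\subset\liminf J_n^+,\qquad \limsup J_n^+\subset K^+,
\end{equation}
and $\limsup J_n^+$ misses the attracting basins of $f$. No dominated splitting is assumed in Sections \ref{sec:trap} and \ref{sec:local}.

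\subsection{Trapping and implosion}\label{sec:trap}

\begin{prop}\label{prop:trap}
Let $\B$ be the basin of a semi-parabolic cycle of $f$. The sequence is trapping at this cycle if and only if $\B\cap\limsup J_n^+=\emptyset$.
\end{prop}

\begin{proof}
If the sequence is trapping, each compact subset of $\B$ lies in $\Int K_n^+$ for large $n$.

Conversely, assume that $\B\cap\limsup J_n^+=\emptyset$ and that trapping fails. Along a subsequence, there are points $b_n\to b\in\B$ and an open neighborhood $V$ of the cycle such that $f_n^{i_n}(b_n)\notin V$, with $i_n\to\infty$. Let $\B_0$ be the component of $\B$ containing $b$. Let $g$ be an iterate of $f$ which fixes $\B_0$ and each point of the cycle. Shrink $V$ so that it is bounded and $\overline{f(V)}\setminus V$ contains no fixed point of $g$. Choose $m$ with $f^j(b)\in V$ for all $j\geq m$. Let $j_n$ be the first time after $m$ at which the $f_n$-orbit of $b_n$ is outside $V$. Then $j_n\to\infty$, and the maps $T_n=f_n^{j_n}$ satisfy $T_n(b_n)\in f_n(V)\setminus V$.

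On any relatively compact domain in $\B_0$, the function $G_n^+\circ T_n=d^{j_n}G_n^+$ is non-negative and pluriharmonic for large $n$. Its value at $b_n$ is bounded. By Harnack's inequality these functions are locally uniformly bounded on $\B_0$. Also $G_n^-\circ T_n\to0$. By (F1), a subsequence of $T_n$ converges to a holomorphic map $T:\B_0\to K^-$, and $G^+\circ T$ is non-negative and pluriharmonic. Since $\B_0\cong\C^2$, the function $G^+\circ T$ is constant. So $T$ is bounded, and hence constant. As $T\circ g=g\circ T$, its value is a fixed point of $g$ in $\overline{f(V)}\setminus V$, a contradiction.
\end{proof}

\subsection{Local dynamics near a non-degenerate cycle}\label{sec:local}

Passing to an iterate, assume that $o$ is a non-degenerate semi-parabolic fixed point, with eigenvalues $\lambda$ and $\nu$. Let $o_n\to o$ be fixed points of $f_n$, with eigenvalues $\lambda_n\to\lambda$ and $\nu_n\to\nu$. All estimates below are uniform for large $n$.

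We use the normal form of Ueda and Hakim \cite{U,Ha}, as adapted in \cite{RT1} and \cite[Proposition 3.4]{RT2}. Here is the construction for our sequence. Straighten the strong stable manifold of $o_n$ to $\{x=0\}$, and linearize $f_n$ on it. The first coordinate of $f_n$ becomes $\sum_{j\geq1}c_j(y)x^j$. Multiplying $x$ by $\prod_{i\geq0}(c_1(\nu_n^iy)/\lambda_n)$ makes $c_1\equiv\lambda_n$. For $j=2,\dots,2q+1$ in turn, the substitution $x\mapsto x+x^j\sum_i v_iy^i$ adds $(\lambda_n^j\nu_n^i-\lambda_n)v_i$ to the coefficient of $x^jy^i$, and leaves the lower powers of $x$ alone. These factors are bounded away from $0$ unless $i=0$ and $j\equiv1\pmod q$. We obtain coordinates on a fixed bidisk, converging as $n\to\infty$, in which $f_n(x,y)=(x_1,y_1)$ with
\[
x_1=\lambda_nx\big(1+a_nx^q+b_nx^{2q}+\bigO(x^{2q+1})\big),\qquad y_1=\nu_ny+\bigO(x).
\]
Non-degeneracy means that $\lim a_n\neq0$.

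We drop the index $n$ from the following quantities:
\[
u=-\frac{\lambda_n^q}{qa_nx^q},\qquad \mu=\lambda_n^{-q},\qquad \kappa=1-\mu,\qquad z=1-\kappa u.
\]
A direct computation gives, with $A$ independent of $(x,y)$ and bounded in $n$,
\begin{equation}\label{eq:rec}
u_1=\mu u+1+e=u+z+e,\qquad z_1=\mu z-\kappa e,\qquad e=\frac Au+\bigO(|u|^{-1-1/q}).
\end{equation}
When $\kappa\neq0$ put $s=\re(1/\kappa)=1-\re\frac{1}{1-\lambda_n^q}$. Condition \eqref{eq:horo} says that $|s|\to\infty$. Since $\re\kappa=s|\kappa|^2$,
\begin{equation}\label{eq:mu}
\log|\mu|=-|\kappa|^2(s+\bigO(1)).
\end{equation}
Let $\U=\{|u|>R,\ |y|<\varrho\}$, where $u=\infty$ is allowed. We take $\varrho$ small and then $R$ large, so that $|e|\leq1/4$ and $|y_1|\leq\varrho'$ on $\U$, for some $\varrho'<\varrho$. These sets form arbitrarily small neighborhoods of $o$.

\begin{lemma}\label{lem:orbit}
Let $\kappa\neq0$. Consider an $f_n$-orbit whose points of index $0\leq j<k$ lie in $\U$ and satisfy $1/2\leq|z_j|\leq2$. Then
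\[
z_k=\mu^ke^{\kappa E},\qquad E=\bigO\big(1+k|\kappa|+\log|u_k|\big),
\]
where the constant depends only on $\U$ and on an upper bound for $|u_0|$.
\end{lemma}

\begin{proof}
By \eqref{eq:rec} and the identity $1/(uz)=1/u+\kappa/z$,
\[
\Log\frac{z_{j+1}}{\mu z_j}=-\kappa\left(\frac A{u_j}+\bigO\big(|\kappa|+|u_j|^{-1-1/q}\big)\right),\qquad
\frac1{u_j}=\Log\frac{u_{j+1}}{u_j}+\bigO\big(|\kappa|+|u_j|^{-2}\big).
\]
Sum over $j<k$, and note that $z_0=1+\bigO(\kappa)$. The real parts of the terms $\Log(u_{j+1}/u_j)$ add up to $\log|u_k/u_0|$. It remains to show that
\[
\sum_{j<k}|u_j|^{-1-1/q}\qquad\text{and}\qquad\sum_{j<k}\Arg\frac{u_{j+1}}{u_j}
\]
are $\bigO(1+k|\kappa|)$. An index with $|\kappa u_j|>1/8$ contributes $\bigO(|\kappa|)$ to each sum. Call a \emph{passage} a maximal run of indices with $|\kappa u_j|\leq1/4$ that contains an index with $|\kappa u_j|\leq1/8$. During a passage $|u_{j+1}-u_j-1|\leq1/2$, so $\re u_j$ increases by at least $1/2$ at each step. Its contribution to the first sum is therefore $\bigO(1)$. Its contribution to the second is at most $2\pi$ in absolute value, because the polygonal path through the points $u_j$ is a graph over the real axis and avoids $0$. Each passage except the last has length at least $1/(12|\kappa|)$, so there are $\bigO(1+k|\kappa|)$ passages.
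\end{proof}

In the situation of the lemma, $2\leq|u_k|\leq4/|\kappa|$. Taking moduli and using \eqref{eq:mu}, we get
\begin{equation}\label{eq:real}
|\kappa|^{-1}\log|z_k|=-k|\kappa|\,(s+\bigO(1))+\bigO(\log|u_k|).
\end{equation}

\begin{prop}[\textbf{Horocyclic perturbations}]\label{prop:horo}
Assume \eqref{eq:horo}. Then the sequence is trapping at $o$. If $S\subset\B$ is compact and $n$ is large, then $S$ lies in the semi-parabolic basin of $o_n$ when $\lambda_n^q=1$, and in a union of attracting basins of $f_n$ otherwise.
\end{prop}

\begin{proof}
For $f$ itself, $u_{j+1}-u_j\to1$ along orbits in $\B$. So there is $m$ such that, for large $n$, the set $f_n^m(S)$ lies in $\U\cap\{\re u>2R\}$ and $|u|$ is uniformly bounded on it. We follow an orbit from this set and show that it never leaves $\U$. This proves trapping, since $\U$ is arbitrarily small.

If $\kappa=0$, then $\re u$ increases by at least $3/4$ at each step. The orbits converge to $o_n$, uniformly on a neighborhood of $S$.

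Let $\kappa\neq0$, so that $|s|$ is large. For fixed $n$, equation \eqref{eq:real} cannot hold for arbitrarily large $k$. Hence there is a first $k$ at which $|u_k|\leq R$ or $|z_k|\notin[1/2,2]$. Suppose that $|u_k|\leq R$. Since $\re u$ increases while $|\kappa u|\leq1/4$, the orbit must have left that disk. So $k|\kappa|$ is bounded below. Also $\log|z_k|=\bigO(\kappa)$. Then \eqref{eq:real} gives $s=\bigO(1)$, which is false for large $n$.

Therefore $|z_k|\notin[1/2,2]$. The left side of \eqref{eq:real} has modulus at least $|\kappa|^{-1}\log2$, which is much larger than $\log|u_k|$. So $\log|z_k|$ and $s$ have opposite signs.

If $s>0$, the orbit has entered $W=\{|z|<1/2,\ |y|<\varrho\}\subset\U$. There $e=\bigO(\kappa)$, and \eqref{eq:rec} and \eqref{eq:mu} give
\[
|z_1|\leq\tfrac12\big(1-\tfrac12s|\kappa|^2\big)+\bigO(|\kappa|^2)<\tfrac12.
\]
The set $W$ is a union of $q$ bidisks, and it is mapped into a compact subset of itself. By the Schwarz lemma, each orbit in $W$ converges to an attracting cycle.

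If $s<0$, the orbit has entered $\{|z|>2,\ |y|<\varrho\}\subset\U$. There again $e=\bigO(\kappa)$, so $|z_1|\geq(1+\frac14|s||\kappa|^2)|z|$. The orbit stays in this set and converges to $o_n$, which is attracting.
\end{proof}

\begin{prop}[\textbf{Other perturbations}]\label{prop:nonhoro}
If \eqref{eq:horo} fails, then the sequence is not trapping at $o$.
\end{prop}

\begin{proof}
Pass to a subsequence on which $\kappa\neq0$ and $s$ is bounded, and suppose that it is trapping. Fix $b\in\B$. There is $m$ such that the $f_n$-orbit of $b$ stays in $\U$ from time $m$ on, for all large $n$. We index the orbit from that time. Then $u_0$ is bounded as $n\to\infty$.

By \eqref{eq:real} and induction, $\log|z_k|=\bigO(|\kappa|\log(1/|\kappa|))$ for $k\leq7/|\kappa|$. So Lemma \ref{lem:orbit} applies with $k=\lfloor2\pi/|\kappa|\rfloor$. Since $s$ is bounded, $\kappa=\pm i|\kappa|+\bigO(|\kappa|^2)$, and $\mu^k=1+\bigO(\kappa)$. The lemma gives
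\[
|\kappa u_k|=|1-z_k|=\bigO(|\kappa|\log|u_k|).
\]
Hence $u_k$ is bounded independently of $n$. As $k\to\infty$ with $n$, this contradicts trapping in a smaller neighborhood of $o$.
\end{proof}

Propositions \ref{prop:trap}, \ref{prop:horo} and \ref{prop:nonhoro} together prove Theorem \ref{thm:impl}.

\subsection{Continuity of $J$ and $J^+$}\label{sec:JJ}

We assume again that $f$ has a dominated splitting on $J$. We pass to the iterate chosen in Section \ref{sec:cones} and keep the notation introduced there. For large $n$, the map $f_n$ satisfies \eqref{eq:cones} and has a saddle $p_n$ near $p$. So the first assertion of Lemma \ref{lem:vert} holds for $f_n$ and $p_n$, with the same $N$ and $\eta$.

\begin{proof}[Proof of Theorem \ref{thm:cont}]
By \eqref{eq:semi} and Theorem \ref{thm:struct}, condition (a) holds exactly when $\limsup J_n^+$ misses every semi-parabolic basin. Theorem \ref{thm:impl} then shows that (a) is equivalent to (c), and to (d) in the non-degenerate case.

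If (a) holds, then $\limsup J_n\subset J^+\cap K^-=J$. Also $J=J^*\subset\liminf J_n$. This proves (b).

Suppose that (a) fails. By (F2), along a subsequence there are points $z_n\in W^s(p_n)$ converging to a point $z\in\Int K^+$. After applying a fixed iterate, we may assume that their forward $f_n$-orbits lie in $X$. Fix $0<\delta'<\min(\eta,r(z))$. The orbit of $z_n$ converges to the cycle of $p_n$, so it has a last point at distance at least $\delta'$ from $J^+$. Rename this point $z_n$, and pass to a subsequence with a new limit $z$. We still have $z\in\Int K^+\cap\limsup J_n^+$, so $z$ lies in a semi-parabolic basin $\B$.

Now $f_n^j(z_n)\in N$ for all $j\geq1$. Lemma \ref{lem:vert} gives vertical graphs $D_{n,j}\subset J_n^+$ of radius $\eta$ at these points. After a diagonal extraction they converge to vertical graphs $D_j\subset K^+$ at $f^j(z)$, with $\diam f^i(D_j)\leq3\eta\,4^{-i}$. The orbit of any point of $D_j$ is exponentially close to that of $z$. It thus converges to the cycle, but not exponentially fast. By (F4), $D_j\subset\B$.

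A subsequence of the $D_j$ converges to a vertical graph in $K^+$ at a point of the cycle. By Lemma \ref{lem:disks}, $G^-$ is not harmonic near the center of this graph. So for some $j$ it is not harmonic on the part $|\upsilon|<\eta/2$ of $D_j$. For large $n$, the function $G_n^-$ is then not harmonic on the corresponding part of $D_{n,j}$. That part must meet $K_n^-$, and the intersection points lie in $J_n$. Hence $\limsup J_n$ meets $D_j\subset\B$, and (b) fails.
\end{proof}

\begin{remark}
The equivalence of (a) and (c), and of (d) in the non-degenerate case, holds for every dissipative H\'enon map for which $\Int K^+$ is a union of attracting and semi-parabolic basins. That part of the proof uses nothing else.
\end{remark}

\subsection{Hyperbolicity of the perturbed maps}\label{sec:hyp}

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
By Theorem \ref{thm:cont}, $J_n\to J$ and $J_n^+\to J^+$. For large $n$ we have $J_n\subset N_0$, and the strictly invariant cones \eqref{eq:cones} give a dominated splitting on $J_n$. So Theorem \ref{thm:struct} applies to $f_n$.

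Since $J_n^+\to J^+$ and $G_n^\pm\to G^\pm$, conditions (i)--(iii) hold for $f_n$ with the same cones and the same $s_0$ and $\eta$. The proof of Proposition \ref{prop:key} uses only these conditions and \eqref{eq:cones}. It therefore holds for $f_n$ with the same $\delta$, while $\epsilon$ may depend on $n$. Its consequence \eqref{eq:fatou} holds as well: the basin of each non-saddle cycle of $f_n$ meets
\[
Z_n=\{w\in K_n^+:\ G_n^-(w)\leq s_0,\ \dist(w,J_n^+)\geq\delta\}.
\]
We have $\limsup Z_n\subset Z$. So for large $n$ the sets $Z_n$ lie in one compact subset $S$ of $\Int K^+$, and $S$ is covered by the attracting and semi-parabolic basins of $f$.

Suppose that $\lambda_n^q\neq1$ at each semi-parabolic cycle of $f$. By Proposition \ref{prop:horo} and the persistence of sinks, $S$ is covered by attracting basins of $f_n$ when $n$ is large. Thus $f_n$ has no semi-parabolic cycle, and it is hyperbolic by Theorem \ref{thm:struct}.
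\end{proof}

\subsection{Two examples}\label{sec:examples}

Our first example shows why all semi-parabolic cycles have to be taken into account. For $\lambda=-1$, it gives the bound $\delta\leq2-\sqrt3$ in the continuity theorem of \cite{RT2}.

\begin{prop}
Let $\nu_0=\sqrt3-2$. There are $\nu_t\to\nu_0$ such that $J^+(H_{-(1+t),\nu_t})$ does not converge to $J^+(H_{-1,\nu_0})$ as $t\to0$.
\end{prop}

\begin{proof}
Up to a linear conjugacy, $H_{\lambda,\nu}(x,y)=(x^2+c-by,x)$, with $b=\lambda\nu$ and $4c=(\lambda+\nu)(2+2b-\lambda-\nu)$. Write an orbit of period dividing $3$ as $x_j=m+u\theta^j+v\theta^{2j}$, where $\theta=e^{2\pi i/3}$. The relations $x_{j+1}+bx_{j-1}=x_j^2+c$ become
\[
(1+b)m=m^2+2uv+c,\qquad v^2=\alpha u,\qquad u^2=\alpha'v,
\]
with $\alpha=\theta+b\theta^2-2m$ and $\alpha'=\theta^2+b\theta-2m$. Where $uv\neq0$, they are equivalent to $uv=\alpha\alpha'$, $u^3=\alpha\alpha'^2$ and
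\[
9m^2+3(1+b)m+2(1-b+b^2)+c=0.
\]
The discriminant of this equation is $9\Delta$, where $\Delta=-7+10b-7b^2-4c$. For $\lambda=-1$ we find $\Delta=-4(b^2-4b+1)$, which vanishes at $b=2-\sqrt3=-\nu_0$. At the double root $m=-(1+b)/6$ we have $\alpha\alpha'=5b/3\neq0$. So $H_{-1,\nu_0}$ has a cycle of period $3$ and multiplicity $2$. This is a non-degenerate semi-parabolic cycle with multiplier $1$.

For $\lambda=-(1+t)$, the polynomial $\Delta(\nu)$ has an isolated zero which tends to $\nu_0$ as $t\to0$. Near that zero, the multiplier of the $3$-cycles is a two-valued analytic function of $\nu$, equal to $1$ only at the zero. By the open mapping theorem we can choose $\nu_t\to\nu_0$ so that one such multiplier lies on the unit circle and differs from $1$. The left side of \eqref{eq:horo} then equals $1/2$ at the $3$-cycle. Theorem \ref{thm:impl} completes the proof.
\end{proof}

The second example is covered by Theorems \ref{thm:cont} and \ref{thm:struct}, and lies outside the range $|\Jac f|<1/d^2$.

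\begin{prop}
The map $f(x,y)=\big(\tfrac{19}{100}(x^5+4)+\tfrac1{20}y,\ x\big)$ has a semi-parabolic fixed point and a dominated splitting on $J$.
\end{prop}

\begin{proof}
The fixed point $(1,1)$ has eigenvalues $1$ and $-1/20$. The open unit bidisk is forward invariant, so it lies in $\Int K^+$. If $R$ is the maximum of $|x|$ on $K$, then $\frac{19}{100}(R^5-4)\leq\frac{21}{20}R$, so $R<2$. A point of $K$ with $|x|^5\leq1/2$ is therefore mapped into the open unit bidisk, because $\frac{19}{100}\cdot\frac92+\frac1{10}<1$. Hence $|x|^5>1/2$ on $J$, and $\frac{19}{20}|x|^4>0.54$ there. It follows that, on $J$, the derivative $(\xi,\upsilon)\mapsto(\frac{19}{20}x^4\xi+\frac1{20}\upsilon,\ \xi)$ maps the cone $|\upsilon|\leq4|\xi|$ into the cone $|\upsilon|\leq3|\xi|$. This gives a dominated splitting.
\end{proof}

\end{document}
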